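# Tunneling estimates and minimal control time for hypoelliptic equations with drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantitative unique continuation for analytic Hörmander operators $\mathcal L=\sum X_i^*X_i+X_0+V$ whose diffusion fields are tangent to the compact fibres of a fibration. The drift is then needed in the bracket condition, the hypersurfaces to be crossed are characteristic, and local unique continuation is false in general.

Under a geometric condition on the drift, we first obtain tunneling estimates for eigenfunctions from any open set. We then prove approximate controllability of $\partial_t+\mathcal L$ in an explicit time, with an exponential bound on the cost of approximate null controls. This covers kinetic Brownian motion on every compact analytic Riemannian or sub-Riemannian manifold.

The main result concerns the Kolmogorov equation with velocities in the unit ball, over such a manifold and with any analytic force field. The support of every solution, whatever its sign, spreads at exactly unit speed. Consequently the minimal time of approximate controllability is the largest distance to the projection of the control region.

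## 1. Introduction and main results

### 1.1. Introduction

On a compact connected manifold $\mathcal M$ with a positive density, consider
$$\mathcal L=\sum_{i=1}^m X_i^*X_i+X_0+V, \tag{1.1}$$
where the $X_i$ are real vector fields and $V$ is a function. All manifolds, bundles and coefficients in this paper are real-analytic. The form (1.1) is only required locally.

When $X_1,\dots,X_m$ alone are bracket generating (type I), Bony [Bo] proved unique continuation. Laurent and Léautaud [LL22] made it quantitative for $X_0=V=0$, obtaining tunneling estimates and approximate controllability with cost. They note in [LL22, Section 1.3.3] that operators of type II, for which $X_0$ is needed to generate, escape their method because it only sees the principal symbol.

In fact no local method can work. Take $g\in C_0^\infty(\mathbb R)$ of Gevrey order $3/2$, and define $c_0=1$ and $3j(3j-1)c_j=c_{j-1}$. Then $\sum_j c_jg^{(j)}(x)v^{3j}$ solves $v\partial_xu=\partial_v^2u$ and has compact support in $x$. We show that uniqueness is restored when the equation holds along an entire compact leaf of the diffusion.

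**Assumption 1.** There is a fibre bundle $\pi:\mathcal M\to\mathcal B$ with connected fibre $\mathcal V$, over a closed manifold of dimension $d$, and one of the following holds.

**(C)** $\mathcal M$ has no boundary, and $X_1,\dots,X_m$ span $\ker d\pi$ at every point.

**(K)** $\mathcal M$ is the closed unit ball bundle of a Euclidean bundle of rank $m$. In local orthonormal frames,
$$\mathcal L=\sum_{j=1}^m v_jW_j-\Delta_v+Y(x,v,\partial_v), \tag{1.2}$$
with the Dirichlet condition on $|v|=1$. The $W_j$ are real vector fields on $\mathcal B$, and $Y$ has order one and coefficients polynomial in $v$.

The term $Y$ accommodates force fields, magnetic fields, friction and Christoffel symbols. In both cases $-\mathcal L$ generates a semigroup on $L^2(\mathcal M)$. Solutions satisfy the usual energy estimate, and locally belong to $L^2_{t,x}H^1_0(\mathcal V)$. In case (C), $H^1_0$ means $H^1$.

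For $\xi\in T_x^*\mathcal B$, consider the function $f_\xi=\langle\xi,d\pi X_0\rangle$ on the fibre over $x$. Let $\operatorname{Crit}(x,\xi)$ be the set of critical values of $f_\xi$ and of its restriction to the boundary of the fibre. A smooth vector field $W$ on $\mathcal B$ is *admissible* if
$$|\langle\xi,W(x)\rangle|\le|c|\qquad\text{for all }(x,\xi)\text{ and all }c\in\operatorname{Crit}(x,\xi).$$

**Assumption 2.** The admissible vector fields are bracket generating.

Let $d_{\mathcal L}(x,y)$ be the infimum of the times needed to go from $x$ to $y$ along successive integral curves of admissible fields. By Chow's theorem, this is a continuous distance. For a nonempty open set $\omega\subset\mathcal M$, put
$$T_\omega=\sup_{x\in\mathcal B}d_{\mathcal L}(x,\pi(\omega)).$$

**Example 1 (Kolmogorov operators).** In case (K), $\operatorname{Crit}(x,\xi)=\{\pm|\xi|_W\}$, where $|\xi|_W^2=\sum\langle\xi,W_j\rangle^2$. If the $W_j$ are bracket generating, Assumption 2 holds and $d_{\mathcal L}$ is their sub-Riemannian distance. The simplest instance is $v\partial_x-\partial_v^2$ on $\mathbb T\times[-1,1]$.

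**Example 2 (Kinetic Brownian motion).** Replace the ball in (1.2) by the sphere, with $m\ge2$. This is case (C), with the same distance. Over a Riemannian manifold it includes the geodesic vector field minus the vertical Laplacian [ABT, RT].

**Example 3 (Nondegenerate drifts).** Assumption 2 holds whenever
$$0\notin\operatorname{Crit}(x,\xi)\qquad\text{for all }\xi\ne0, \tag{1.3}$$
since all small vector fields are then admissible. In case (C), this open condition says that $X_0$, the $X_i$ and the $[X_i,X_0]$ span $T\mathcal M$.

### 1.2. Main results

Assumptions 1 and 2 are in force, and $\omega$ is any nonempty open subset of $\mathcal M$.

#### 1.2.1. Eigenfunction tunneling

**Theorem 1.1.** Let $\mathcal L\varphi=\lambda\varphi$. The constants below are independent of $\varphi$ and $\lambda$.

(i) In case (C), suppose that the brackets of weight at most $k$ span $T\mathcal M$, where $X_0$ has weight two and the other fields have weight one. Then
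$$\|\varphi\|_{L^2(\mathcal M)}\le Ce^{C|\lambda|^{k/2}}\|\varphi\|_{L^2(\omega)}.$$

(ii) In either case, if (1.3) holds, then
$$\|\varphi\|_{L^2(\mathcal M)}\le Ce^{C|\lambda|}\|\varphi\|_{L^2(\omega)}.$$

Part (i) has the same exponent as the type I estimate of [LL22]. Part (ii) improves on it for $k=3$, and is optimal for kinetic Brownian motion on the round sphere (Appendix A).

#### 1.2.2. Quantitative approximate observability

Consider the free and the controlled equations
$$(\partial_t+\mathcal L)u=0,\quad u(0)=u_0;\qquad\qquad(\partial_t+\mathcal L)y=1_\omega g,\quad y(0)=y_0. \tag{1.4}$$

**Theorem 1.2.** Let $T>2T_\omega$. If $u_0\in L^2$ and $u=0$ on $(0,T)\times\omega$, then $u_0=0$. Moreover, there is $\kappa>0$ such that, for all $u_0\in H^1_0(\mathcal M)$ and $\mu\ge1$,
$$\|u(T)\|_{L^2}\le e^{\kappa\mu}\|u\|_{L^2((0,T)\times\omega)}+\frac1\mu\|u_0\|_{H^1}. \tag{1.5}$$

The adjoint $\mathcal L^*$ satisfies the same assumptions, with the same distance. By duality, (1.4) is approximately controllable in $L^2$. Also, for $0<\varepsilon\le1$, some control with $\|g\|_{L^2}\le e^{C/\varepsilon}\|y_0\|_{L^2}$ achieves $\|y(T)\|_{H^{-1}}\le\varepsilon\|y_0\|_{L^2}$.

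#### 1.2.3. The minimal time for the Kolmogorov equation

For waves, twice the largest distance is the sharp time, because a wave can focus before it spreads. Our main result says that solutions of the Kolmogorov equation never do this.

**Theorem 1.3.** Assume (K).

(i) Let $0\neq u_0\in L^2(\mathcal M;\mathbb C)$ and $S=\pi(\operatorname{supp}u_0)$. The support of $u$ in $(0,\infty)\times\mathcal M$ is exactly
$$\{(t,x,v):\ d_{\mathcal L}(x,S)\le t\}.$$

(ii) For every $T>0$, the closure of the set of states reachable from $y_0=0$ in time $T$ is
$$L^2\big(\{(x,v):\ d_{\mathcal L}(x,\pi(\omega))<T\}\big).$$
In particular, approximate controllability holds for $T>T_\omega$ and fails for $T<T_\omega$.

(iii) Estimate (1.5) holds for every $T>T_\omega$.

### 1.3. Comparison to other works

The control theory of type II operators has relied on Fourier analysis and explicit formulas. The papers [BZ, Be, BHHR] treat Kolmogorov-type equations with control regions invariant in $x$. The papers [LM, BP, AM] treat quadratic operators on the whole space under thickness conditions. Koenig [Ko] disproved null controllability from a vertical band for the drift $v^2\partial_x$. We know of no published result giving unique continuation from an arbitrary open set for a general class of type II operators, or the minimal time of Theorem 1.3.

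For nonnegative solutions, statements like Theorem 1.3(i) go back to the maximum principle of Bony [Bo] and the support theorem of Stroock and Varadhan [SV]. Positivity is essential in both. Theorem 1.3(ii) is a kinetic counterpart of the local approximate controllability of waves that follows from Tataru's theorem [Ta].

We use several ideas from elsewhere.

- Deducing uniqueness from microlocal analyticity and exterior normals is classical [Hö, Sections 8.5–8.6], [Sj].
- Retaining only low frequency information, with exponentially small errors, comes from [LL19].
- The complex deformation in Section 3 is that of Aguilar and Combes [AC].
- For sums of squares, it is known that compactness in some variables can restore analyticity [CH].

### 1.4. Sketch of the proofs and plan of the paper

Section 2 attaches a closed *essential support* to a sequence of solutions violating the desired inequality. The problem becomes that of restricting the exterior normals of this set.

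In Section 3 we view $\partial_t+\mathcal L$ as a first order operator on the base, with coefficients acting on $L^2(\mathcal V)$. At a complex frequency of size $R$, its symbol is a non-selfadjoint Schrödinger operator. Away from the critical values we invert it with a loss $e^{C\sqrt R}$, which is harmless in the analytic category. The equation therefore has the uniqueness properties of a hyperbolic equation whose speeds are given by $\operatorname{Crit}$.

Section 4 excludes half of the remaining normals in case (K). We continue a Laplace transform of the solution to imaginary time. At the real frequency $R$ the evolution is almost unitary, whereas at the frequency $R+iK\sqrt R$ it is strongly damped. A holomorphic function cannot behave so differently at such close points unless it is exponentially small.

The theorems are deduced in Section 5.

### 1.5. Some remarks and further comments

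In Example 2, finite speed of propagation and Theorem 1.2 only place the minimal time in $[T_\omega,2T_\omega]$. Our proof of Theorem 1.3 does not extend to the sphere, because the gradient of $v_1$ vanishes at its minimum there.

We do not claim that the cost in (1.5) is optimal. Diffusions with noncompact leaves are not covered.

## 2. Negligible sequences

### 2.1. Definitions and first properties

Fix integers $N=N_n\to\infty$. A sequence in a normed space is *moderate* if it is $O(e^{CN})$ for some $C$. It is *tiny* if it is $O(e^{-CN})$ for every $C$.

Let $U\subset\mathbb R^D$ be open. A *test sequence* consists of smooth functions $\phi_n$, possibly Banach valued and supported in a fixed compact subset of $U$, such that for some $A$
$$\|\partial^\alpha\phi_n\|_\infty\le A^NN^{|\alpha|},\qquad|\alpha|\le N/A. \tag{2.1}$$
Test sequences are stable under products, derivatives and analytic changes of variables. They are also stable under multiplication by functions that are holomorphic and moderate on a fixed complex neighbourhood of the support.

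A *cutoff* $\chi_n$ is an Ehrenpreis sequence [Hö, Theorem 1.4.2]. It takes values in $[0,1]$, equals one near a prescribed compact set, is supported in a prescribed neighbourhood of it, and satisfies $|\partial^{\alpha+\beta}\chi_n|\le C_\alpha(CN)^{|\beta|}$ for $|\beta|\le N$.

By (2.1), $\|\widehat\phi_n(\xi)\|\le C^N(N/|\xi|)^j$ for $0\le j\le N/A$. So, given $\delta>0$, truncating $\widehat\phi_n$ to $|\xi|\le A_1N$ with $A_1$ large gives
$$\phi_n=\phi_n^\flat+O(\delta^N)\quad\text{uniformly on }\mathbb R^D. \tag{2.2}$$
Here $\phi_n^\flat$ is entire and moderate on bounded sets.

**Definition 2.1.** Let $H$ be a Hilbert space and let $u_n$ be moderate in $L^2(U;H)$. We call $u_n$ *negligible* in an open set if $\int\phi_nu_n$ is tiny for every scalar test sequence in that set. The *essential support* $F$ is the complement of the largest such set.

Partitions of unity made of cutoffs show that this largest set exists. The tiny bounds are uniform over families of test sequences with a common support and a common $A$, as one sees by choosing a nearly worst member for each $n$.

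**Lemma 2.2.**

(a) Let $\phi_n$ be a test sequence with values in the bounded operators from $H$ to a Banach space, supported in a compact set $\mathsf K$. If $\mathsf K\cap F=\emptyset$, then $\int\phi_nu_n$ is tiny. If $u_n$ is bounded and $O$ is a neighbourhood of $\mathsf K\cap F$, then
$$\Big\|\int\phi_nu_n\Big\|\le C\sup_O\|\phi_n\|+\text{tiny}.$$

(b) If $F=\emptyset$ and $\|u_n\|_{H^s(U;H)}=o(N^s)$ for some $s\in(0,1]$, then $u_n\to0$ in $L^2_{\rm loc}$.

(c) If $u_n=u$ for all $n$, then $F=\operatorname{supp}u$.

*Proof.* If $\chi_n$ is a cutoff supported away from $F$, then $\widehat{\chi_nu_n}$ is uniformly tiny on $|\xi|\le A_1N$, for every $A_1$.

Together with (2.2), this gives the first claim of (a). The second follows by splitting $\phi_n$ with a cutoff supported in $O$.

For (b), we get $\|\chi_nu_n\|_{L^2}\le\text{tiny}+CN^{-s}\|u_n\|_{H^s}$.

For (c), a subsequence of $\chi_n$ converges uniformly to some $\chi$, and $\widehat{\chi u}=0$. Hence $\operatorname{supp}u\subset F$. The other inclusion is clear. ∎

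### 2.2. A criterion for negligibility

Let $D_r\subset\mathbb C^D$ be the polydisc of radius $r$, and write $\|b\|_r=\sup_{D_r}|b|$ for holomorphic $b$.

**Lemma 2.3.** Let $u_n$ be bounded. Let $\psi$ be holomorphic and bounded on $D_r$ and real on real points, with $\psi(0)=0$ and $\psi\le0$ on $F\cap D_r$. Let $\chi_n$ be a cutoff supported in $D_{r/4}$ and equal to one near $0$. Set
$$G(\tau,b)=\int e^{\tau\psi}b\,\chi_nu_n\,dz.$$
Suppose there are $c>0$ and $\zeta$, with $|\zeta|=1$ and $\operatorname{Re}\zeta>0$, such that for every large $A$, with $R=AN$ and $n$ large,
$$\|G(R\zeta,b)\|\le e^{-cR}\|b\|_r\qquad\text{for all }b.$$
Then $0\notin F$.

*Proof.* The constants $c_1,c_2,\delta$ below are independent of $A$. Let $\|b\|_r\le1$ and $\varepsilon>0$.

By Lemma 2.2(a), $\|G(Rw,b)\|\le e^{\varepsilon R}$ on the half disc $|w|\le2$, $\operatorname{Re}w\ge0$, for $n$ large. Applying the hypothesis to $be^{R(w-\zeta)\psi}$ gives the bound $e^{-cR/2}$ on a fixed small disc around $\zeta$. By Hopf's lemma, the harmonic measure of this disc is at least a multiple of $\operatorname{Re}w$ for $|w|\le1$. Since $\log\|G\|$ is subharmonic,
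$$\|G(Rw,b)\|\le e^{(\varepsilon-c_1\operatorname{Re}w)R},\qquad|w|\le1,\ \operatorname{Re}w\ge0. \tag{2.3}$$

Next we use the identity
$$e^{-Rs^2/4}=\sqrt{R/\pi}\int_{\mathbb R}e^{R(w^2+ws)}\,d\xi,\qquad w=\delta+i\xi,$$
with $s=\psi-y$ and $|y|\le\delta$. For $|\xi|\le1/2$ we apply (2.3) with $\varepsilon=\delta^2$. For $|\xi|>1/2$ we use the Gaussian factor and the trivial bound $\|G\|\le Ce^{C\delta R}$. For $\delta$ small this gives
$$\Big\|\int e^{-R(\psi-y)^2/4}b\,\chi_nu_n\Big\|\le e^{-2c_2R}.$$

Put $k_R=\sqrt{R/4\pi}\int_{-\delta}^\delta e^{-R(\psi-y)^2/4}dy$, so that $0\le k_R\le1$. After decreasing $c_2$,
$$\Big\|\int k_Rb\,\chi_nu_n\Big\|\le e^{-c_2R}\|b\|_r,\qquad1-k_R\le e^{-c_2R}\ \text{ where }|\psi|\le\delta/2.$$

Finally, let $\phi_n$ be a test sequence supported where $\chi_n=1$ and $|\psi|<\delta/2$. Given $\delta'>0$, take $b=\phi_n^\flat$ from (2.2). Then
$$\Big\|\int\phi_nu_n\Big\|\le C\delta'^N+e^{C'N-c_2AN},$$
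with $C'$ independent of $A$. Since $A$ is arbitrarily large, the left side is tiny. ∎

### 2.3. Exterior normals

A covector $\nu\ne0$ is an *exterior normal* to a closed set $F$ at $z_0\in F$ if $\nu=dh(z_0)$ for a $C^2$ function $h$ such that $h|_F$ has a local maximum at $z_0$.

We use the Bony–Brezis theorem [Hö, Theorem 8.5.11]: *if a smooth vector field $W$ satisfies $\langle\nu,W\rangle\le0$ for all exterior normals $\nu$, then $F$ is invariant under the forward flow of $W$.*

## 3. A Holmgren–John theorem along the fibres

In a local trivialization, with $z=(t,x)$, the operator $P=\partial_t+\mathcal L$ reads
$$P=a(z,v)\cdot\partial_z+L(z,v,\partial_v). \tag{3.1}$$
Here $a$ is real, and $L$ is elliptic on $\mathcal V$ with positive principal symbol. The operator $\mathcal L$ has the same form, with $z=x$.

Call $\nu$ *regular* at $z_0$ if $0$ is not a critical value of $f=a(z_0,\cdot)\cdot\nu$, either on $\mathcal V$ or on $\partial\mathcal V$. Thus $(\sigma,\xi)$ is regular for $P$ exactly when $-\sigma\notin\operatorname{Crit}(x,\xi)$.

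For regular $\nu$ there is an analytic vector field $Z$ on $\mathcal V$, tangent to the boundary, with
$$Zf>0\quad\text{on }\{f=0\}. \tag{3.2}$$
In case (C), take $Z=\nabla f$. In case (K), $f$ has the form $\sigma+v\cdot e$, and we take $Z=e-(v\cdot e)v$.

### 3.1. Step 1: Approximate solutions of the transposed equation

**Proposition 3.1.** Let $\nu$ be regular at $0$ for an operator of the form (3.1). Let $\Phi$ be holomorphic near $0$, with $d\Phi(0)=\zeta\nu$, $|\zeta|=1$ and $\operatorname{Im}\zeta>0$.

For each small $r$ there are $c,C>0$ with the following property. If $R\ge C$, $|\lambda|\le rR$, $\|b\|_r\le1$ and $\|g\|_{L^2(\mathcal V)}\le1$, then
$$(P^t-\lambda)(e^{R\Phi}w)=e^{R\Phi}(bg+g')$$
for some holomorphic maps $w:D_{r/2}\to H^2\cap H^1_0(\mathcal V)$ and $g':D_{r/2}\to L^2(\mathcal V)$ satisfying
$$\|w\|\le e^{C\sqrt R},\qquad\|g'\|\le e^{-cR}.$$

The same holds with scalar values if $P$ is a scalar analytic second order operator in $z$ and $\nu$ is noncharacteristic.

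*Proof.* **Truncation.** Give the Hardy space of $D_r$ the norm $(\sum|c_\alpha|^2r^{2|\alpha|})^{1/2}$. Let $\mathcal E$ be the subspace of polynomials of degree at most $r^2R$, and $\Pi_{\mathcal E}$ the orthogonal projection onto it. Multiplication by $h$ has norm at most $\|h\|_r$, and $\partial_{z_j}$ has norm at most $rR$ on $\mathcal E$. Put
$$Q=\Pi_{\mathcal E}\,e^{-R\Phi}(P^t-\lambda)e^{R\Phi}:\ (H^2\cap H^1_0)(\mathcal V;\mathcal E)\to L^2(\mathcal V;\mathcal E).$$

It suffices to show that $\|Q^{-1}\|\le e^{C\sqrt R}$. Indeed, take $w=Q^{-1}\Pi_{\mathcal E}(bg)$. The error $g'$ has Hardy norm at most $e^{C'\sqrt R}$ and only contains degrees larger than $r^2R$. On $D_{r/2}$ it is therefore $O(2^{-r^2R/2}e^{C'\sqrt R})$.

In the scalar case, $R^{-2}Q$ is a nonzero constant plus $O(r)$, and we are done.

**Deformation.** Give $\mathcal V$ the metric defined by the principal symbol of $L$ at $z=0$. The flow of $Z$ induces a unitary group $U_\theta$ on $L^2(\mathcal V)$, with generator $Z^\sharp=Z+\frac12\operatorname{div}Z$. It preserves $H^2\cap H_0^1$.

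By analyticity, $Q_\theta=U_\theta QU_{-\theta}$ extends holomorphically to a fixed small disc $|\theta|<\theta_1$, and
$$Q_\theta=-\operatorname{div}(1+E_2)\nabla+E_1-R\big(\zeta f\circ e^{\theta Z}+E_0\big).$$
The coefficients are operators on $\mathcal E$. Uniformly in $R$, we have $\|E_2\|_{C^1}=O(r+|\theta|)$ and $\|E_0\|_\infty=O(r)$, and $E_1$ is of order one with bounded coefficients. Hence $Q_\theta$ is Fredholm of index zero, and
$$\|w\|_{H^2}\le C(\|Q_\theta w\|+R\|w\|),\qquad\|w\|_{H^1}\le C(\|Q_\theta w\|+\sqrt R\|w\|). \tag{3.3}$$
The same is true of its adjoint.

Let $h=\bar\zeta(i-\varepsilon f)$, with $\varepsilon>0$ so small that $\operatorname{Re}h>0$. By (3.2), for small $\theta_0>0$,
$$\operatorname{Re}\big(-h\zeta\,f\circ e^{i\theta_0Z}\big)=\varepsilon f^2+\theta_0Zf+O(\theta_0^2)\ge c\theta_0.$$
For $r\ll\theta_0$ and $R$ large, it follows that
$$\operatorname{Re}(hQ_{i\theta_0}w,w)\ge c'(\|\nabla w\|^2+R\|w\|^2).$$
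So $Q_{i\theta_0}$ is invertible, and its inverse is uniformly bounded on $L^2$.

**Return to the real fibre.** By the analytic Fredholm theorem, the set of $\theta$ at which $Q_\theta$ is not invertible is discrete. It is invariant under small real translations, because $Q_{\theta+s}=U_sQ_\theta U_{-s}$. Hence it is empty.

Let $\Pi'$ be the spectral projection of $iZ^\sharp$ on $[-K\sqrt R,K\sqrt R]$. If $g_0=\Pi'g_0$, then $U_\theta g_0$ is entire in $\theta$, with norm at most $e^{K\sqrt R|\theta|}\|g_0\|$. The function $w_\theta=Q_\theta^{-1}U_\theta g_0$ satisfies $\partial_\theta w_\theta=Z^\sharp w_\theta$. Using (3.3) and Gronwall's lemma from $i\theta_0$ to $0$, we get
$$\|Q^{-1}\Pi'\|_{L^2\to L^2}\le e^{C_K\sqrt R}.$$

By duality, $\|\Pi'w\|\le e^{C_K\sqrt R}\|Q^*w\|$. On the other hand, (3.3) gives
$$\|(1-\Pi')w\|\le\frac{\|Z^\sharp w\|}{K\sqrt R}\le\frac CK(\|w\|+\|Q^*w\|).$$
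Taking $K=2C$ bounds $Q^{-1}$ on $L^2$ by $e^{C\sqrt R}$. The $H^2$ bound follows from (3.3). ∎

### 3.2. Step 2: Exterior normals are not regular

**Theorem 3.2.** Let $u_n\in L^2(U;H^1_0(\mathcal V))$ solve $Pu_n=0$ and be bounded in $L^2(U;L^2(\mathcal V))$. Then no exterior normal to the essential support is regular. For a bounded sequence of solutions of a scalar analytic second order equation, every exterior normal is characteristic.

*Proof.* Suppose that $\nu$ is a regular (or noncharacteristic) exterior normal at $0$. For $C$ large, $\psi=\nu\cdot z-Cz\cdot z$ satisfies $\psi\le-|z|^2$ on $F$ near $0$.

Apply Proposition 3.1 with $\zeta=e^{i\pi/4}$, $\Phi=\zeta\psi$ and $\lambda=0$. Testing the equation against $\chi_ne^{R\Phi}w$ gives
$$\langle G(R\zeta,b),g\rangle=-\int\chi_ne^{R\Phi}\langle u_n,g'\rangle-\int\langle u_n,[P^t,\chi_n]e^{R\Phi}w\rangle.$$
On $F$ we have $\operatorname{Re}\Phi\le-|z|^2/\sqrt2$, and the commutator vanishes near $0$. By Lemma 2.2(a), both terms are $O(e^{-c'R})$ for $R=AN$, with $c'>0$ independent of $A$. Lemma 2.3 gives $0\notin F$, a contradiction. ∎

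### 3.3. Step 3: Propagation inside the fibres

In case (K) we will use the following identity twice. Let $\phi$ be supported in $[-r,r]^{d+1}$ and put $I(\phi)=\int\phi u_n\,dz$. Expanding the coefficients of (1.2) in $z$ gives
$$\Delta_vI(\phi)=\sum_\alpha\Big(Y_\alpha I(z^\alpha\phi)-\sum_ia_{\alpha,i}(v)\,I(\partial_i(z^\alpha\phi))\Big). \tag{3.4}$$
The $Y_\alpha$ have order one. Their coefficients and the $a_{\alpha,i}$ are polynomials of bounded degree and of size $O(C^{|\alpha|})$.

Set $|\phi|_j=\max_{|\beta|\le j}(r/N)^{|\beta|}\|\partial^\beta\phi\|_\infty$. For $1\le j\le N$,
$$|z^\alpha\phi|_j\le(2r)^{|\alpha|}|\phi|_j,\qquad|\partial_i\phi|_{j-1}\le(N/r)|\phi|_j. \tag{3.5}$$
We fix $r$ small, so that the series in (3.4) converges geometrically.

**Proposition 3.3.** Let $u_n$ be solutions on $(0,T)\times\mathcal M$ with initial data bounded in $L^2$. Their scalar essential support in $(0,T)\times\operatorname{Int}\mathcal M$ is the preimage of a closed set $F\subset(0,T)\times\mathcal B$. In every trivialization, $F$ is the essential support of $u_n$ as an $L^2(\mathcal V)$-valued sequence.

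*Proof.* Exterior normals to the scalar essential support are characteristic, so they annihilate vertical vectors. By the Bony–Brezis theorem, this set is a union of fibres.

Vector valued negligibility implies scalar negligibility, by Lemma 2.2(a). Conversely, let $z_0\notin F$. Let $\chi_n(z,v)$ be a cutoff in a small chart around an interior point of the fibre over $z_0$. The cone $|\xi_v|\ge|\xi_z|$ is noncharacteristic. By [Hö, Theorem 8.6.1 and Lemma 8.4.4],
$$|\widehat{\chi_nu_n}(\xi_z,\xi_v)|\le C(CN/|\xi_v|)^N\quad\text{in this cone}.$$
The constant is uniform on bounded sets of $L^2$ solutions, by Baire's theorem.

Fix $A$, and let $|\xi_z|\le AN$ and $A'\ge A$ be large. The transform is tiny on $|\xi_v|\le A'N$. Its $L^2(d\xi_v)$ norm on the complement is $O((C/A')^{N/2})$. Since $A'$ is arbitrary, the whole $L^2(d\xi_v)$ norm is tiny.

By (2.2), $u_n$ is negligible near $z_0$ with values in $L^2(\mathcal V')$, where $\mathcal V'$ is a neighbourhood of the chosen point of the fibre. In case (C), a finite covering concludes the proof.

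In case (K) we use the global elliptic Carleman estimate [FI]. It provides a smooth $\Psi$ such that, for $w\in H^2\cap H^1_0(\mathcal V)$ and $N$ large,
$$\|w\|_*:=N\|e^{N\Psi}w\|+\|e^{N\Psi}\nabla w\|\le CN^{-1/2}\|e^{N\Psi}\Delta w\|+e^{CN}\|w\|_{L^2(\mathcal V')}.$$
Put $\Sigma_j=\sup_{|\phi|_j\le1}\|I(\phi)\|_*$, which is moderate. For any $\delta\in(0,1/2)$, (3.4) and (3.5) give
$$\Sigma_j\le CN^{-1/2}\Sigma_{j-1}+\text{tiny},\qquad\text{uniformly for }\delta N\le j\le N.$$
By iteration, $\Sigma_{\lfloor2\delta N\rfloor}$ is tiny. Since $\delta$ is arbitrary, $u_n$ is negligible near $z_0$ with values in $L^2(\mathcal V)$. ∎

## 4. The Kolmogorov equation: fronts do not recede

We now assume (K), and take $u_n$ and $F$ as in Proposition 3.3.

**Theorem 4.1.** Every exterior normal $(\sigma,\xi)$ to $F$ satisfies $\sigma=-|\xi|_W$.

By Theorem 3.2, we only have to exclude $\sigma=|\xi|_W=1$.

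### 4.1. Two preliminary lemmata

Let $\Pi_\ell$ be the projection of $L^2(\mathcal V)$ onto the functions whose spherical harmonics have degree at most $\ell$. The operators in (3.4) change the degree by at most some $\ell_1$. Put $\Pi=\Pi_{(\ell_1+1)N+\ell_1}$.

**Lemma 4.2.** The sequence $(1-\Pi)u_n$ is negligible. The integral of $P\Pi u_n$ against any operator valued test sequence is tiny.

*Proof.* If $w\in H^2\cap H^1_0$ and $\Pi_\ell w=0$, then $\ell\|w\|\le\|\nabla w\|\le\ell^{-1}\|\Delta w\|$. Set
$$\Sigma_j=\sup_{|\phi|_j\le1}\|\nabla(1-\Pi_{N+j\ell_1})I(\phi)\|.$$
By (3.4) and (3.5), $\Sigma_j\le CN^{-1}\Sigma_{j-1}$ for $j\le N$. So $u_n'=(1-\Pi_{(\ell_1+1)N})u_n$ is negligible with values in $H^1_0$. Since $P\Pi u_n=[P,\Pi]u_n'$, both claims follow from Lemma 2.2(a). ∎

Write $\mathsf a=1+v_1\ge0$. The next lemma is the source of the asymmetry in Theorem 4.1.

**Lemma 4.3.** For every $\gamma>0$ there is $K>0$ with the following property. For $R$ large and $q\in[\frac12,2]$, the Dirichlet operator $H=i(-\Delta-qR\mathsf a)+K\sqrt R\,\mathsf a$ satisfies
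$$\|e^{-sH}\|\le5e^{-\gamma\sqrt R\,s},\qquad s\ge0.$$

*Proof.* Wei's theorem [We, Theorem 1.3] states that an m-accretive operator satisfies $\|e^{-sH}\|\le e^{\pi/2-s\Lambda}$, where $\Lambda=\inf\{\|(H-i\lambda)w\|:\lambda\in\mathbb R,\ \|w\|=1\}$. With $h=R^{-1/2}$, it therefore suffices to exclude
$$(-h^2\Delta-q\mathsf a-\mu)w=iKh\,\mathsf aw+g,\qquad\|w\|=1,\quad\|g\|\le\gamma h,\quad\mu\in\mathbb R. \tag{4.1}$$

Put $E=\|h\nabla w\|$ and $\delta=\gamma/K$. Pairing (4.1) with $w$ gives
$$\int\mathsf a|w|^2\le\delta,\qquad\mu\le E^2+\gamma h.$$
Let $0<\varepsilon<1/2$. Take a smooth $0\le\vartheta\le1$, supported in $|v+e_1|\le\varepsilon$ and equal to one on $|v+e_1|\le\varepsilon/2$. Pairing (4.1) with $\mathsf aw$ and with $\mathsf a\vartheta^2w$ gives
$$\int\mathsf a|h\nabla w|^2\le(4+E^2)\delta+O(h),\qquad\int\mathsf a\vartheta^2|h\nabla w|^2\le(2\varepsilon+E^2)\delta+O(h). \tag{4.2}$$

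Consider the vector field
$$Z=\vartheta\,\Big(e_1+\frac{v+e_1}{2\varepsilon}\Big).$$
It satisfies $|Z|\le\frac32\vartheta$ and $Z\mathsf a\ge\vartheta$, and $Z\cdot v\le0$ on the boundary. On $|v+e_1|<\varepsilon/2$ its differential is $(2\varepsilon)^{-1}\mathrm{Id}$. Elsewhere in the ball, $\mathsf a\ge\frac12|v+e_1|^2\ge\varepsilon^2/8$.

Take the real part of the scalar product of (4.1) with $2Zw+(\operatorname{div}Z)w$. By Rellich's identity, the left side equals
$$2\operatorname{Re}\int DZ(h\nabla w)\cdot h\nabla\bar w+q\int(Z\mathsf a)|w|^2-\int_{|v|=1}(Z\cdot v)|h\nabla w|^2+O(h^2).$$
By (4.2), this is at least
$$\frac{E^2}\varepsilon+\frac12-C_\varepsilon\delta(1+E^2)-o(1).$$
Again by (4.2), the right side is at most
$$3\gamma\sqrt{2\varepsilon}+6\gamma E+o(1)\le3\gamma\sqrt{2\varepsilon}+18\gamma^2\varepsilon+\frac{E^2}{2\varepsilon}+o(1).$$
The $o(1)$ terms are uniform in $\mu$, $q$ and $w$ as $h\to0$. Choosing $\varepsilon$ small, then $K$ large, then $h$ small, gives a contradiction. ∎

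We now prove Theorem 4.1, in four steps.

### 4.2. Step 1: A family of characteristic phases

Suppose that $\sigma=|\xi|_W=1$. Choose coordinates $x=(x_1,x')$ and translate time, so that the point is $z=0$ and the normal is $dt+dx_1$. Near $0$ we have $t+x_1\le C_0|z|^2$ on $F$.

At the covector $dx_1$ we have $\partial_{\xi_1}|\xi|_W^2=2$. So the Cauchy–Kovalevskaya theorem provides an analytic function $\rho(x,\alpha)$, for $\alpha\in\mathbb C^{d-1}$ small, with
$$\sum_j(W_j\rho)^2=1,\qquad\rho|_{x_1=0}=\alpha\cdot x'-k_1\,x'\cdot x',\qquad\partial_{x_1}\rho(0,0)=1.$$

We have $\rho(x,0)=x_1-k_1|x'|^2+O(|x_1||x|)$. Hence, for small real $z$,
$$t+\rho(x,0)+2|z|^2\le2(t+x_1)_++C(k_1)t^2-(k_1-3)|x'|^2.$$
On $F$ near $0$, $(t+x_1)_+\le6C_0(t^2+|x'|^2)$. Taking $k_1=12C_0+3$ and then $k_2$ large, we obtain
$$q\,(t+\rho(x,0))-\tfrac{k_2}2t^2\le-|z|^2\quad\text{on }F\text{ near }0,\qquad q\in[\tfrac12,2].$$

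Define
$$\Phi(z;\zeta,\alpha,\theta)=\zeta\,(t+\rho(x,\alpha))-\tfrac{k_2}2(t-\theta)^2.$$
Since $\rho(0,\alpha)=0$, for $|\zeta-1|\le\frac12$ and small complex $\alpha,\theta$ we have
$$\operatorname{Re}\Phi\le-\tfrac12|z|^2+C(|\alpha|^2+|\theta|^2)\quad\text{on }F\text{ near }0. \tag{4.3}$$

The functions $t,\rho,\partial_\alpha\rho$ vanish at $z=0$ and form a coordinate system there. They are linear combinations of $\theta$ and of the derivatives of $\Phi$ in its parameters. So there are holomorphic functions $h_j,h_j'$ of $z$ and of the parameters such that
$$z_j=h_j\cdot\partial_{(\zeta,\alpha,\theta)}\Phi+\theta h_j'. \tag{4.4}$$

Choose an analytic family $\mathcal R(x,\alpha)\in SO(m)$ with $\mathcal Re_1=(W_j\rho)_j$. If $m=1$, first reverse the frame if necessary. By Proposition 3.3, changing the frame does not change $F$, so we may assume that $\mathcal R(x,0)=\mathrm{Id}$.

Write $\mathcal R^*w(v)=w(\mathcal Rv)$. The rotation fields $\Omega_j$ have norm $O(\ell)$ on the range of $\Pi_\ell$. Hence $\mathcal R^*\Pi_\ell$ extends holomorphically in $(x,\alpha)$, with norm at most $e^{C\ell|\alpha|}$.

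### 4.3. Step 2: The transform and its equation

Fix $r$ small, so that all the analytic functions above are bounded on $D_{3r}$, and fix $\chi_n$ as in Lemma 2.3. Let $\eta>0$ be small, and put
$$R=AN\ \text{ with }A\ge1/\eta,\qquad p=\eta^2R.$$
From now on, constants $C,C_i$ are independent of $\eta$, $A$, $n$ and of the constant $K$ chosen in Step 4. All estimates hold for $n$ large.

Define the holomorphic $L^2(\mathcal V)$-valued functions
$$\mathcal U_b(\zeta,\alpha,\theta)=\int e^{R\Phi}\,b(z)\chi_n(z)\,\mathcal R(x,\alpha)^*\Pi u_n(z)\,dz.$$
By (4.3) and Lemma 2.2(a),
$$\|\mathcal U_b\|\le e^{C_1p}\|b\|_r\qquad\text{for }|\zeta-1|\le\tfrac12,\quad|\alpha|,|\theta|\le4\eta. \tag{4.5}$$

For real $\alpha$, conjugating by $\mathcal R^*$ amounts to writing (1.2) in another orthonormal frame. In that frame the transport term applied to $\rho$ equals $\mathcal Rv\cdot\mathcal Re_1=v_1$. Also $\partial_t\Phi=\zeta-\partial_\theta\Phi$. Integrating by parts in $z$, we find, for $\|b\|_{2r}\le C$,
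$$(\partial_\theta-\Delta_v-R\zeta\mathsf a)\,\mathcal U_b=\sum_jY_j\,\mathcal U_{b_j}+O_{L^2}(e^{-2p}). \tag{4.6}$$

The sum is finite. The $Y_j$ are fixed operators of order at most one in $v$. Each $b_j$ is a combination of $b$ and its first derivatives, with coefficients analytic in $(x,\alpha)$.

The remainder has two parts. The part coming from $P\Pi u_n$ is tiny by Lemma 4.2. The part coming from $\partial\chi_n$ is supported away from $0$, so it is $O(e^{-2p})$ by (4.3) and Lemma 2.2(a) when $\eta$ is small.

### 4.4. Step 3: Bernstein inequalities and lower order terms

For $0\le s\le\eta$ and $y=(y_0,y',y_d)\in\mathbb C^{d+1}$ with $|y|\le3$, set
$$G_b(s,y)=e^{-C_2p\,y\cdot y}\,\mathcal U_b\big(1+\tfrac{y_0}6,\ \eta y',\ \eta y_d+is\big),\qquad C_2=2C_1+2.$$
Let $\beta$ be either $0$ or $\beta_1=6K/\sqrt R$. Let $\Gamma_\beta$ be the closed real unit ball, translated by $i\beta$ in the variable $y_0$. Define
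$$S_\beta(s)=e^{-p}+\sup_{\Gamma_\beta}\|G_1(s,\cdot)\|,\qquad S_\beta^*(s)=e^{-p}+\sup_{\|b\|_r\le1}\ \sup_{\Gamma_\beta}\|G_b(s,\cdot)\|.$$

Let $y\in\Gamma_\beta$, let $e$ be a real unit vector, and let $\|b\|_r\le1$. Consider $\tau\mapsto G_b(s,y+\tau e)$ on the unit disc. It is bounded by $S^*_\beta(s)$ for real $\tau$: outside $\Gamma_\beta$, the Gaussian factor and (4.5) make it at most $e^{-p}$. It is bounded by $e^{Cp}S_\beta^*(s)$ on the whole disc. The two constants theorem in the two half discs gives
$$\|G_b(s,y+\tau e)\|\le e^{Cp|\operatorname{Im}\tau|}S^*_\beta(s),\qquad|\tau|\le\tfrac12. \tag{4.7}$$

Write $\|\cdot\|_y=|e^{-C_2p\,y\cdot y}|\,\|\cdot\|$. Cauchy's inequality on $|\tau|=1/p$ yields
$$\|\partial_{(\zeta,\alpha,\theta)}\,\mathcal U_b\|_y\le C\eta R\,S_\beta^*(s)\qquad\text{on }\Gamma_\beta. \tag{4.8}$$

**Freezing the amplitude.** We claim that
$$S_\beta^*\le2S_\beta. \tag{4.9}$$
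Fix a point of $\Gamma_\beta$, and let $\partial$ be a derivative in one of the parameters. The difference $\partial\,\mathcal U_b-R\,\mathcal U_{b\,\partial\Phi}$ comes from differentiating $\mathcal R^*$. It is a sum of terms $\Omega_j\mathcal U_{c_jb}$ with $\|c_j\|_r\le C$. Since $\|\Omega_j\Pi\|\le CN\le C\eta R$, (4.8) gives
$$\|\mathcal U_{b\,\partial\Phi}\|_y\le C\eta S_\beta^*.$$

Now write $b=b(0)+\sum z_j\tilde b_j$ with $\|\tilde b_j\|_r\le2/r$, and insert (4.4). As $|\theta|\le2\eta$, we get $S_\beta^*\le S_\beta+C\eta S_\beta^*$. This proves (4.9) for small $\eta$.

Combining (4.7) with (4.9) gives
$$S_0(s)\le4e^{C_3K\eta^2\sqrt R}S_{\beta_1}(s),\qquad S_{\beta_1}(s)\le4e^{C_3K\eta^2\sqrt R}S_0(s). \tag{4.10}$$

**The lower order terms.** Pair (4.6) with $\mathcal U_b\in H^1_0(\mathcal V)$ and move the $Y_j$ to the second factor. By (4.8) and (4.9),
$$\|\nabla\mathcal U_b\|_y^2\le CRS_\beta^2+CS_\beta\|\nabla\mathcal U_b\|_y.$$
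Thus $\|\nabla\mathcal U_b\|_y\le C\sqrt R\,S_\beta$ whenever $\|b\|_{2r}\le C$.

Apply this to the amplitudes $b_j$ that appear in (4.6) for $b=1$. Since $\partial_s=i\partial_\theta$, we conclude that on $\Gamma_\beta$
$$\big\|\big(\partial_s+i(-\Delta-R\zeta\mathsf a)\big)G_1\big\|\le C_4\sqrt R\,S_\beta(s). \tag{4.11}$$

### 4.5. Step 4: Comparison in imaginary time

Choose $\gamma=6C_4+3$. Then choose $K$ from Lemma 4.3, and finally $\eta$ so small that $C_3K\eta\le1$.

On $\Gamma_0$ the number $\zeta$ is real, so the free evolution in (4.11) is unitary. Duhamel's formula and Gronwall's lemma, applied backwards from $s=\eta$, give
$$S_0(0)\le e^{C_4\eta\sqrt R}S_0(\eta).$$

On $\Gamma_{\beta_1}$ we have $R\zeta=qR+iK\sqrt R$ with $q\in[\frac12,2]$. Lemma 4.3 gives
$$S_{\beta_1}(s)\le e^{-p}+5e^{-\gamma\sqrt Rs}S_{\beta_1}(0)+5C_4\sqrt R\int_0^se^{-\gamma\sqrt R(s-s')}S_{\beta_1}(s')\,ds'.$$
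By Gronwall's lemma,
$$S_{\beta_1}(\eta)\le e^{5C_4\eta\sqrt R}\big(e^{-p}+5e^{-\gamma\eta\sqrt R}S_{\beta_1}(0)\big).$$

We chain these two bounds, using (4.10) at $s=\eta$ and at $s=0$:
$$S_0(0)\le4e^{-p+(6C_4+1)\eta\sqrt R}+80\,e^{-\eta\sqrt R}S_0(0).$$
For $n$ large the last term is absorbed. With (4.9), this gives $S_0^*(0)\le e^{-p/2}$.

Take $y=0$, and remove $\Pi$ by Lemma 4.2. With $\psi=\Phi(\cdot\,;1,0,0)$, we obtain
$$\Big\|\int e^{R\psi}b\,\chi_nu_n\,dz\Big\|\le e^{-\eta^2R/4}\|b\|_r.$$
The number $\eta$ does not depend on $A$. So Lemma 2.3 applies with $\zeta=1$ and shows that $0\notin F$. This contradiction proves Theorem 4.1. ∎

## 5. Proofs of the main results

### 5.1. Global propagation

**Proposition 5.1.** Let $F$ be as in Proposition 3.3.

(a) If $F$ does not meet $(0,T)\times\pi(\omega)$, then it does not meet
$$\{(t,x):\ d_{\mathcal L}(x,\pi(\omega))<\min(t,T-t)\}.$$

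(b) In case (K), if $(t_0,x_0)\in F$, $t_1<T$ and $d_{\mathcal L}(x_0,x_1)<t_1-t_0$, then $(t_1,x_1)\in F$.

*Proof.* (a) Suppose that $(t_1,x_1)\in F$ lies in this set. Choose a compact interval $J\subset(0,T)$ around $t_1$ and a smooth function $k$ on $J$ with $|k'|\le1$ and $k(t_1)=0$, whose value at both endpoints is some $s_1>d_{\mathcal L}(x_1,\pi(\omega))$. The set
$$F'=\{(s,x):\ s<s_1,\text{ and }(t,x)\in F\text{ for some }t\in J\text{ with }k(t)\le s\}$$
is closed in $(-\infty,s_1)\times\mathcal B$.

Let $(\sigma,\xi)=dh$ be an exterior normal to $F'$ at $(s_0,x_0)$, and let $t_0$ be a corresponding time. Then $t_0$ is interior to $J$. Also $\sigma\le0$, because $F'$ is stable under increasing $s$.

The function $h(s_0+k(t)-k(t_0),x)$ has a local maximum on $F$ at $(t_0,x_0)$. If $\xi\ne0$, Theorem 3.2 gives $-\sigma k'(t_0)\in\operatorname{Crit}(x_0,\xi)$. In all cases, $\sigma+\langle\xi,W\rangle\le0$ for every admissible $W$.

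Thus $F'$ is forward invariant under all the fields $\partial_s+W$. It contains $(0,x_1)$, so it contains a point over $\pi(\omega)$. This contradicts the hypothesis.

(b) By Theorem 4.1 and the Bony–Brezis theorem, $F$ itself is forward invariant under $\partial_t+W$ for every admissible $W$, including $W=0$. ∎

### 5.2. Proof of Theorems 1.2 and 1.3

**Uniqueness for $T>2T_\omega$.** Apply Proposition 5.1(a) to the constant sequence $u$. It gives $u=0$ near $t=T/2$, hence for all later times. If $F$ were nonempty, $t$ would attain its maximum on $F$. Then $dt$ would be an exterior normal, although it is regular. So $u=0$ and $u_0=0$.

**Estimate (1.5).** We use the energy bound
$$\|u\|_{H^1((0,T)\times\mathcal M)}\le C\|u_0\|_{H^1}.$$
To obtain it, commute the equation with the fields $\chi(x)\partial_{x_j}$ in finitely many trivializations. They are tangent to the boundary. The second order part of each commutator is vertical, and is absorbed by the dissipation. This bounds $\partial_xu$. Parabolic regularity on each fibre then bounds $\partial_tu$.

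Let $T>2T_\omega$, or $T>T_\omega$ in case (K). If (1.5) fails for every $\kappa$, there are $\mu_n\ge1$ and solutions $u_n$ with
$$\|u_n(T)\|=1,\qquad\|u_n(0)\|_{H^1}\le\mu_n,\qquad\|u_n\|_{L^2((0,T)\times\omega)}\le e^{-n^2\mu_n}.$$
Take $N=\lceil n\mu_n\rceil$. The sequence $u_n/\mu_n$ has bounded data and is tiny on $(0,T)\times\omega$.

By Propositions 3.3 and 5.1, $u_n$ is negligible on $J\times\mathcal B$ for some open interval $J$. This interval is a neighbourhood of $T/2$ if $T>2T_\omega$, and is $(0,T-T_\omega)$ in case (K). Since $\|u_n\|_{H^1}=o(N)$, Lemma 2.2(b) shows that $u_n\to0$ in $L^2_{\rm loc}(J\times\mathcal M)$. Then $u_n(T)\to0$, a contradiction. This proves Theorem 1.2 and Theorem 1.3(iii).

**The support.** Let $x_0\in S$. Since $u(t)\to u_0$ in $L^2$, points of $F$ accumulate at $(0,x_0)$. By Proposition 5.1(b) and the continuity of $d_{\mathcal L}$, the closed set $F$ contains $\{d_{\mathcal L}(x,S)\le t\}$. By Proposition 3.3, the support of $u$ contains all the fibres over this set.

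The converse inclusion is finite speed of propagation. The function $\delta=d_{\mathcal L}(\cdot,S)$ is 1-Lipschitz along admissible flows. Friedrichs regularization gives smooth functions $\delta_\varepsilon$ with $|\delta_\varepsilon-\delta|\le\varepsilon$ and $|d\delta_\varepsilon|_W\le1+\varepsilon$. The energy inequality then yields
$$\|e^{\tau\delta_\varepsilon}u(t)\|\le e^{((1+\varepsilon)\tau+C)t+\tau\varepsilon}\|u_0\|.$$
Letting $\tau\to\infty$ and then $\varepsilon\to0$ proves Theorem 1.3(i).

**Reachable states.** A function is orthogonal to all reachable states exactly when the solution of the adjoint equation issued from it vanishes on $(0,T)\times\omega$. By (i), applied to $\mathcal L^*$, this means that the function vanishes on $\{d_{\mathcal L}(x,\pi(\omega))<T\}$. This is (ii). ∎

### 5.3. Proof of Theorem 1.1

Put $\Lambda=(1+|\lambda|)^{k/2}$ in (i), where necessarily $k\ge2$, and $\Lambda=1+|\lambda|$ in (ii). If the estimate fails, there are normalized eigenfunctions with $\|\varphi_n\|_{L^2(\omega)}\le e^{-n^2\Lambda_n}$.

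Take $N=\lceil n\Lambda_n\rceil$ and $T>2T_\omega$. By Proposition 5.1(a), $e^{-\lambda_nt}\varphi_n$ is negligible near $t=T/2$. Testing against $e^{\lambda_nt}\chi_n(t)\phi_n(x)$ shows that $\varphi_n$ is negligible on all of $\mathcal B$.

(i) The subelliptic estimate of Rothschild and Stein [RS] reads $\|w\|_{H^{2/k}}\le C(\|\mathcal Lw\|+\|w\|)$. It gives $\|\varphi_n\|_{H^{2/k}}=o(N^{2/k})$. By Lemma 2.2(b), $\varphi_n\to0$, a contradiction.

(ii) We claim that, near each point of $\mathcal B$, a normalized eigenfunction extends holomorphically in $x$ to a fixed neighbourhood, with $L^2(\mathcal V)$ norm at most $e^{C\Lambda}$. Granting this, $\chi_n\overline{\varphi_n}$ is a vector valued test sequence. Then $\int\chi_n\|\varphi_n\|^2dx$ is tiny, which again contradicts the normalization.

To prove the claim, work near $x=0$ and fix a unit covector $\xi_0$. By (1.3), Proposition 3.1 applies to $\mathcal L$ with $\Phi=-ix\cdot\xi_0-x\cdot x/2$. As in Theorem 3.2, with a fixed smooth cutoff $\chi$ near $0$, it gives
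$$\Big\|\int e^{R\Phi}b\,\chi\varphi\,dx\Big\|\le e^{-cR}\|b\|_r,\qquad R\ge C\Lambda. \tag{5.1}$$

Fourier inversion along the contour $\xi+\frac i2|\xi|(z-x)$ gives
$$(\chi\varphi)(z)=\frac1{(2\pi)^d}\int\!\!\int e^{i(z-x)\cdot\xi-|\xi|(z-x)^2/2}\Big(1+\frac i2(z-x)\cdot\frac\xi{|\xi|}\Big)(\chi\varphi)(x)\,dx\,d\xi.$$
For small complex $z$ and $\xi/|\xi|$ near $\xi_0$, the kernel equals $e^{|\xi|\Phi}b$ with $\|b\|_r\le Ce^{c|\xi|/2}$. By (5.1), the inner integral is exponentially small for $|\xi|\ge C\Lambda$.

Changing $\chi$ away from $0$ only adds an exponentially small term, so finitely many directions $\xi_0$ suffice. The frequencies $|\xi|\le C\Lambda$ contribute at most $e^{C'\Lambda}$. The claim follows. ∎

## Appendix A. On the optimality of Theorem 1.1(ii)

Let $\mathcal M=SO(3)$ be the unit tangent bundle of the round sphere. Let $\mathcal L=-X_1^2+X_0$, where $X_1$ rotates the fibres and $X_0$ is the geodesic field.

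Let $\varrho$ be the irreducible representation of dimension $2\ell+1$, with weight basis $(e_j)_{|j|\le\ell}$. In it, $\mathcal L$ acts as $\mathcal L_\ell=\operatorname{diag}(j^2)+J$, where $J$ is tridiagonal, skew-Hermitian and of norm $\ell$.

Put $D=\operatorname{diag}(j^2+\ell)$ and $B=D^{-1/2}JD^{-1/2}$. Then $B$ is skew-Hermitian, $\|B\|\le1$, and
$$(\mathcal L_\ell+\ell)^{-1}=D^{-1/2}(1+B)^{-1}D^{-1/2}.$$
Let $\mu_j$ be the eigenvalues of this matrix. Taking the real part of the trace, and using Weyl's inequality, we get
$$\sum|\mu_j|\ge\tfrac12\operatorname{tr}D^{-1}\ge c\ell^{-1/2},\qquad\sum|\mu_j|^{3/4}\le\operatorname{tr}D^{-3/4}\le C\ell^{-1/4}.$$
So some $|\mu_j|$ is at least $c'/\ell$. Hence $\mathcal L_\ell$ has a unit eigenvector $w$ with eigenvalue $|\lambda|\le C\ell$.

For $|j|\ge C'\sqrt\ell$, the eigenvalue equation gives $|w_j|\le\frac14(|w_{j-1}|+|w_{j+1}|)$. Therefore $|w_j|\le2^{C''\sqrt\ell-|j|}$.

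The function $\varphi(g)=\sqrt{2\ell+1}\,(\varrho(g)w,e_\ell)$ is a normalized eigenfunction of $\mathcal L$. If $\pi(g)$ is at distance $\vartheta$ from the north pole, Wigner's formula gives
$$|(\varrho(g)e_j,e_\ell)|\le2^\ell\sin^{\ell-j}(\vartheta/2).$$
Let $\omega=\{\sin(\vartheta/2)<1/16\}$. We use this bound for $j\le\ell/2$ and the decay of $w_j$ for $j>\ell/2$. The result is
$$\|\varphi\|_{L^2(\omega)}\le Ce^{-c\ell}\le Ce^{-c'|\lambda|}.$$
By Theorem 1.1, $|\lambda|\to\infty$ as $\ell\to\infty$. The exponent in Theorem 1.1(ii) is therefore optimal.
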